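# Area-minimizing singularities with logarithmic convergence and with arbitrary topology

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every integer $p\ge3$ we construct an area-minimizing current in Euclidean space, with an isolated singularity, that approaches its smooth multiplicity-one tangent cone at the exact rate $|\log r|^{-1/(p-2)}$. So the logarithm in Simon's uniqueness theorem cannot be removed for minimizers, and its exponent can be arbitrarily small. We also show that for every closed orientable manifold $M$ and all large $k$, the manifold $M\times(\mathbb S^3)^k$ is the link of an area-minimizing cone.

## 1. Introduction

### The rate of convergence to a tangent cone

Suppose that an area-minimizing current has, at some point, a multiplicity-one tangent cone with smooth link. The following results are known.

- Allard and Almgren [AA] proved that if the cone is integrable, then it is unique and is approached at a power rate $r^\alpha$.
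- White [W] proved a power rate for all two-dimensional minimizers.
- Simon [S] proved uniqueness without integrability. His method gives only a rate $|\log r|^{-\alpha}$. Engelstein, Spolaor and Velichkov [ESV] obtained this rate for almost-minimizers, through a log-epiperimetric inequality.
- Adams and Simon [AS] constructed *stationary* submanifolds that converge to a non-integrable cone at the rate $|\log r|^{-1/(p-2)}$. Here $p\ge3$ is the order of the first nonconstant term of the reduced area functional, and a sign condition is assumed.

The Adams–Simon examples are the evidence for sharpness cited in [ESV]. They are obtained by solving the minimal surface equation. To my knowledge, it has remained open whether slow convergence can occur for an area *minimizer*. We show that every Adams–Simon rate occurs.

**Theorem A.** *For every integer $p\ge3$ there are $n,N$ and an oriented embedded $n$-dimensional submanifold $\Sigma\subset B_1\setminus\{0\}\subset\mathbb R^N$ with the following properties.*

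1. *The multiplicity-one current $[\![\Sigma]\!]$ has no boundary in $B_1$ and is area-minimizing there.*
2. *Its tangent cone at $0$ is the multiplicity-one cone over a closed connected embedded submanifold $L\subset\mathbb S^{N-1}$.*
3. *As $r\to0$,*
$$d_{\mathcal H}\big(r^{-1}\Sigma\cap\mathbb S^{N-1},L\big)\asymp|\log r|^{-\frac1{p-2}},\qquad \frac{\mathcal H^n(\Sigma\cap B_r)}{r^n}-\frac{\mathcal H^{n-1}(L)}n\asymp|\log r|^{-\frac p{p-2}}.$$

Here $d_{\mathcal H}$ is Hausdorff distance, and $\asymp$ means that the ratio of the two sides lies between positive constants.

### The topology of links

The same construction addresses the question of which manifolds are links of area-minimizing cones. The classical examples come from calibrations, group actions and isoparametric foliations; see [HaL, L, TZ]. Recent additions include hypercones with spherical links [C] and the hypercones of [GLW].

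Zhang [Z1] proved that if $L$ is a closed embedded minimal submanifold of a sphere, then its minimal product with enough spheres spans an area-minimizing cone. In [Z2] he constructed further minimal submanifolds from weighted minimal surfaces and from self-shrinkers that are nondegenerate modulo rotations. These results need a solution of a geometric equation as input. The next theorem needs only a manifold.

**Theorem B.** *Let $M$ be a closed connected smooth manifold of positive dimension. For all sufficiently large $k$, the manifold $M\times(\mathbb S^3)^k$ embeds minimally in a round sphere. If $M$ is orientable, the embedding can be chosen so that the cone over it is area-minimizing.*

Every finitely presented group is the fundamental group of a closed orientable 4-manifold. This gives:

**Corollary.** *Every finitely presented group is the fundamental group of the link of an area-minimizing cone with an isolated singularity.*

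All our examples have large dimension and codimension. We make no claim about hypersurfaces.

### Method

We use the key idea of [Z1]. A minimal product of $k$ copies of a submanifold has curvature $O(\sqrt k)$ and normal radius of order $k^{-1/2}$. Lawlor's criterion [L] needs only curvature at most $ck$ and normal radius at least $C/k$.

In §2 we extend this idea to submanifolds that are not cones, by taking many copies of the *fibre* of a fibred submanifold. In §§3–4 we construct fibres whose volume encodes an arbitrary system of polynomial equations. Theorems A and B are proved in §5 and §6.

## 2. Many copies force minimization

The first result is a non-conical version of Lawlor's vanishing calibration [L]. We write $|A_\nu|$ for the Frobenius norm of the shape operator.

**Proposition 2.1.** *Let $n\ge12$. Let $\Sigma$ be an oriented, relatively closed, minimal $n$-submanifold of $B_2\setminus\{0\}\subset\mathbb R^N$ with $\mathcal H^n(\Sigma\cap B_r)=O(r^n)$. Suppose that for all $x,y\in\Sigma$ and all unit normals $\nu$ at $x$,*
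$$|A_\nu|\le\frac n{12|x|},\qquad \operatorname{dist}(y-x,T_x\Sigma)\le\frac{n|y-x|^2}{24|x|}.\tag{2.1}$$
*Then $[\![\Sigma]\!]$ has no boundary in $B_1$ and is area-minimizing there.*

*Proof.* The area bound excludes boundary at the origin.

If $0\le z<12|x|/n$ and $y\in\Sigma\setminus\{x\}$, then (2.1) gives
$$|x+z\nu-y|^2-z^2=|y-x|^2-2z\langle\nu,y-x\rangle>0.$$
Also $I-zA_\nu$ is invertible. So the points $x+z\nu$ form an open tube, on which the projection $\pi(x+z\nu)=x$ is well defined and smooth. Put
$$r=|x|,\qquad t=z/r,\qquad \sigma=n^2t^2/9,\qquad g(t)=1-\sigma.$$

On $\Sigma$ let $\eta=\frac1n\iota_{x^\top}\mathrm{vol}$. Minimality gives $d\eta=\mathrm{vol}$. Moreover $dr\wedge\eta=\frac rn|\nabla r|^2\mathrm{vol}$.

Define $\alpha=g(t)\pi^*\eta$ where $t\le3/n$, and $\alpha=0$ elsewhere. Where $t\le 3/n$ we have $\frac34r\le|x+z\nu|\le\frac54r$. Hence this region is relatively closed in $B_1\setminus\{0\}$, and $\alpha$ is locally Lipschitz on $B_1\setminus\{0\}$. For $0<t<3/n$,
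$$d\alpha=\Big(g-\frac{tg'}n|\nabla r|^2\Big)\pi^*\mathrm{vol}+\frac{g'}r\,dz\wedge\pi^*\eta .$$
The two terms are orthogonal.

Let $\kappa_i$ be the eigenvalues of $A_\nu$ and let $J=\prod(1-z\kappa_i)$. The map $d\pi$ is $(I-zA_\nu)^{-1}$ on $T_x\Sigma$ and zero on the normal space, and $|z\kappa_i|\le\frac14$. Thus $|\pi^*\mathrm{vol}|=1/J$ and $|\pi^*\eta|\le5r/(4nJ)$. Using $\sigma^2\le\sigma$,
$$J^2|d\alpha|^2\le\Big(1-\big(1-\tfrac2n\big)\sigma\Big)^2+\tfrac{25}{36}\sigma\le1-\Big(1-\tfrac4{n^2}-\tfrac{25}{36}\Big)\sigma\le1-\tfrac5{18}\sigma.$$
On the other hand, $\sum\kappa_i=0$ and $\log(1-s)\ge-s-s^2$ for $|s|\le\frac14$. Therefore
$$J^2\ge1-2z^2|A_\nu|^2\ge1-\sigma/8.$$

So $d\alpha$ has comass at most one almost everywhere. It is smooth near $\Sigma$ and restricts to the volume form of $\Sigma$. Since $\alpha$ is bounded, $d\alpha$ is also its distributional derivative across the origin.

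Mollifying $\alpha$ gives smooth exact forms of comass at most one that converge to $d\alpha$ at each point of $\Sigma$. For $s<1$, any competitor for $[\![\Sigma\cap B_s]\!]$ can be projected into $\overline B_s$ without increasing its mass. Evaluating the mollified forms on it and passing to the limit shows that its mass is at least $\mathcal H^n(\Sigma\cap B_s)$. ∎

Let $U$ be a Euclidean space with unit sphere $\mathbb S(U)$, and let $\Omega\subset U\setminus\{0\}$ be an open cone. A **fibre over $\Omega$** is a closed manifold $F$ of positive dimension with a smooth map $\rho:F\to\operatorname{Hom}(U,V)$, where $V$ is Euclidean, such that
$$\rho^T\rho=I,\qquad\rho^Td\rho=0,$$
and such that $(x,g)\mapsto\rho(g)x$ is an injective immersion of $\Omega\times F$.

**Proposition 2.2.** *Fix finitely many orientable fibres over $\Omega$, a compact set $\mathcal K\subset\Omega\cap\mathbb S(U)$, and $c>0$. There is $k_0$ such that the following holds for $k\ge k_0$.*

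*Choose $(F_i,\rho_i)$, $1\le i\le k$, from the given fibres. Choose $\lambda_i\ge c/\sqrt k$ with $\sum\lambda_i^2=1$. Let $\gamma(s)=e^{-s}\omega(s)$, $s>s_0$, where $\omega(s)\in\mathcal K$ and $|\omega'|,|\omega''|\le1$. If*
$$\Sigma=\{(\lambda_1\rho_1(g_1)x,\dots,\lambda_k\rho_k(g_k)x):x\in\gamma,\ g_i\in F_i\}$$
*is minimal, then it is area-minimizing in a ball about $0$.*

*Proof.* The submanifold $\Sigma$ is embedded and orientable, has dimension $n>k$, and has area $O(r^n)$ in $B_r$. We check (2.1). By scaling we may work at a point with $|x|=1$. All constants below are independent of $k$ and $\gamma$.

The tangent space is the orthogonal sum of the direction of $\gamma$ and the directions of the $F_i$. For a unit normal $\nu=(\nu_i)$, the entries of $A_\nu$ in an adapted orthonormal basis are:

- $O(|\nu_i|/\lambda_i)$ on $F_i\times F_i$;
- zero on $F_i\times F_j$ for $i\ne j$;
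- $O(|\nu_i|)$ on $\gamma\times F_i$;
- $O(1)$ on $\gamma\times\gamma$.

Hence $|A_\nu|\le C\sqrt k$.

Now take two points $Y=(\lambda_iy_i)$ and $Y'=(\lambda_iy_i')$ of $\Sigma$, with $y_i=\rho_i(g_i)x$ and $y_i'=\rho_i(g_i')x'$. Then
$$|x'-x|+\operatorname{dist}(g_i,g_i')\le C|y_i'-y_i|.\tag{2.2}$$
For $\frac12\le|x'|\le2$ this follows from compactness and the injective immersion property. Otherwise it follows from $|y_i'-y_i|\ge(1+|x'|)/3$.

The bounds on $\omega$ give $x'-x=e+O(|x'-x|^2)$ for some $e\in T_x\gamma$. By Taylor's formula and (2.2), there are $\xi_i\in T_{g_i}F_i$ with
$$y_i'-y_i=\rho_i(g_i)e+d\rho_i(\xi_i)x+O(|y_i'-y_i|^2).$$
The vector $e$ is the same for all $i$, so the leading terms, multiplied by $\lambda_i$, form a tangent vector of $\Sigma$. Therefore
$$\operatorname{dist}(Y'-Y,T_Y\Sigma)\le C\sum_i\lambda_i|y_i'-y_i|^2\le C\sqrt k\,|Y'-Y|^2.$$
Since $n>k$, (2.1) holds for large $k$. Rescale and apply Proposition 2.1. ∎

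## 3. Fibres with prescribed volume

Let $E=\{t\in\mathbb R^3:t_1+t_2+t_3=0\}$. For $\{a,b,c\}=\{1,2,3\}$ put
$$R_a(t)=(t_b-t_c)^2-|t|^2.$$
Then $R_1+R_2+R_3=0$, and $R_1,R_2,|t|^2$ form a basis of the rational quadratic forms on $E$. We identify quadratic forms with symmetric operators.

From now on $U=\bigoplus_{j\ge0}U_j$ is a finite orthogonal sum of *lines* $\mathbb R$ and *planes* $E$, and $U_0$ is a line. We write $x=(x_j)$. The cone $\Omega$ is the set where every line coordinate is positive and $t_1>0$ in every plane.

A **norm form** is a linear combination of the $|x_j|^2$. A **triple** consists of three quadratic forms
$$P_a(x)=\delta R_a(x_i)+\sum_jc_{aj}|x_j|^2,\qquad a=1,2,3,$$
where $\delta\in\{0,1\}$, $8c_{aj}\in\mathbb Z$ and $c_{aj}-c_{bj}\in\mathbb Z$. If $\delta=1$, then $U_i$ must be a plane, and we say that the triple *uses* it. A triple is **balanced** if $P_1+P_2+P_3=0$. A finite family of triples is **admissible** if no plane is used twice.

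**Proposition 3.1.** *Let $(P^\beta_a)$ be an admissible family, indexed by $\beta$. Let $D\in\frac18\mathbb Z$ be sufficiently large, and let $n_\beta\ge4D$ be integers. Put*
$$G=\prod_\beta(\mathbb S^3)^{n_\beta},\qquad w(x)=\prod_{\beta,a}\big(D|x|^2+P_a^\beta(x)\big)^{n_\beta/2}.$$
*There is a fibre $(G/\Gamma,\rho)$ over $\Omega$ with the following properties.*

1. *For a submanifold $X\subset\Omega$, the submanifold $\{\rho(g)x:x\in X,\ g\in G\}$ has volume element $\mathrm{const}\cdot w\,d\mathrm{vol}_X\,dg$ and mean curvature vector*
$$\rho(g)\big(H_X-(\nabla\log w)^\perp\big).\tag{3.1}$$
*The same holds for $k^{-1/2}(\rho(g_1),\dots,\rho(g_k))$, with $w^k$ in place of $w$.*
2. *The group $\Gamma$ consists of the elements equal to $(-1)^{\epsilon_\beta}$ in every factor of $(\mathbb S^3)^{n_\beta}$, where*
$$\sum_\beta\epsilon_\beta\cdot8(D+c^\beta_{1j})\equiv0\pmod2\quad\text{for every }j.\tag{3.2}$$

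Formula (3.1) is a reduction of Hsiang–Lawson type [HsL]. For monomial weights it appears in [Z2]. The new feature is that the forms $R_a$ do not commute.

*Proof.* **Elementary maps.** View $\mathbb S^3$ as the unit quaternions, with imaginary units $e_a$ and left-invariant fields $X_aq=qe_a$. The vectors $u_a=qe_a\bar q$ are orthonormal, and $X_au_b=2\sum_c\varepsilon_{abc}u_c$. Consider the following maps $\phi$, whose values are linear isometries defined on $\mathbb R$ or on $E$.

| $\phi$ | domain | $Q_a^\phi$ |
|---|---|---|
| $1$ | $\mathbb R$ | $0$ |
| $q$ | $\mathbb R$ | $1$ |
| $u_b$ | $\mathbb R$ | $4(1-\delta_{ab})$ |
| $t\mapsto\sum t_b\,u_b\otimes u_b$ | $E$ | $8(I+R_a)$ |

Each satisfies
$$\phi^T\phi=I,\quad\phi^TX_a\phi=0,\quad\langle X_a\phi\,t,X_b\phi\,t\rangle=\delta_{ab}Q_a^\phi(t),\quad X_a^2\phi=-\phi\, Q_a^\phi.\tag{3.3}$$
This is immediate for the first three rows. For the last row it follows from the formulas
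$$X_1\phi\,t=2(t_2-t_3)(u_2\otimes u_3+u_3\otimes u_2),\qquad X_1^2\phi\,t=-8(t_2-t_3)(u_2\otimes u_2-u_3\otimes u_3)$$
and their cyclic permutations.

**Construction.** Fix $\beta$ and $j$. Put $\mu_a=8(D+c^\beta_{aj})$, reduced by $8$ if triple $\beta$ uses $U_j$. Let $s\in\{1,\dots,8\}$ be the common residue of the $\mu_a$ modulo $8$. Set
$$\ell_a=(\mu_b+\mu_c-\mu_a-s)/8.$$
These are integers of size $D+O(1)$, and $s+4(\ell_b+\ell_c)=\mu_a$.

Form a list with $s$ copies of $q$ and $\ell_a$ copies of each $u_a$. If $\beta$ uses $U_j$, add one map of the last type. Pad the list with copies of $1$ to length $n_\beta$. The sum of the $Q_a^\phi$ over this list is the restriction of $8(DI+P_a^\beta)$ to $U_j$.

For fixed $j$, concatenate these lists over $\beta$ to get $\phi_1,\dots,\phi_d$, where $d=\sum n_\beta$. By admissibility, at most one entry is of the last type. Let $\Pi$ be the group of permutations of the $d$ factors of $G$ that preserve each group of $n_\beta$ factors. For $g=(q_1,\dots,q_d)$ define
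$$\rho_j(g)x_j=|\Pi|^{-1/2}\Big(\phi_{\sigma(1)}(q_1)\otimes\dots\otimes\phi_{\sigma(d)}(q_d)\Big)_{\sigma\in\Pi}.$$
Here $x_j$ is inserted into the entry of the last type if there is one. Otherwise it is appended as an extra tensor factor. Let $\rho=\bigoplus\rho_j$.

**Mean curvature.** Let $X_{a,i}$ denote $X_a$ acting on $q_i$. By (3.3), $\rho^T\rho=I$ and $\rho^Td\rho=0$, and the vectors $X_{a,i}\rho\,x$ are mutually orthogonal. For $i$ in the group $\beta$ we also get
$$|X_{a,i}\rho\,x|^2=\frac8{n_\beta}\big(D|x|^2+P_a^\beta(x)\big)=:Q_a^\beta(x),\qquad\sum_{i\in\beta}X_{a,i}^2\rho=-n_\beta\,\rho\, Q_a^\beta.$$
For large $D$ the forms $Q_a^\beta$ are positive definite. So we have an immersion with the stated volume element. Its Laplacian is
$$\Delta_X+\nabla^X\log w\cdot\nabla^X+\sum_{\beta,a}Q_a^\beta(x)^{-1}\sum_{i\in\beta}X_{a,i}^2.$$
Apply this to $\rho(g)x$ and use $\nabla\log w=\sum_{\beta,a} n_\beta Q_a^\beta x/Q_a^\beta(x)$. The result is (3.1). The $k$-fold map satisfies the same identities with $kn_\beta$ in place of $n_\beta$.

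**Injectivity.** Suppose $\rho(g)x=\rho(g')x'$ with $x,x'\in\Omega$. For each $i$, some component of $\rho_0(g)x_0$ is a nonzero decomposable tensor with $q_i$ as its $i$-th factor. Hence $q_i'=z_iq_i$ with $z_i=\pm1$.

The $u_a$ are even in $q$. So each component of $\rho_j(g')$ is the corresponding component of $\rho_j(g)$ times a sign. It follows that $x_j'=\pm x_j$. By the definition of $\Omega$, we get $x'=x$, and all these signs are $+1$.

Each sign is a product of $z_i$ over $s=s(\beta,j)$ factors from each group $\beta$, and all choices of factors occur. Since $1\le s<n_\beta$, all the signs are $+1$ exactly when $z$ is constant on each group and (3.2) holds. ∎

## 4. Encoding polynomial equations

We say that some functions **cut out $X$ cleanly** if $X$ is a submanifold, is open in their common zero set, and has the common kernel of their differentials as its tangent space at each point. The next lemma is in the spirit of the universality theorems for linkages [KM].

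**Lemma 4.1.** *Let $X$ be a bounded submanifold of a Euclidean space, cut out cleanly by finitely many rational polynomials. Then there is an admissible family of balanced triples, with integer coefficients, that cleanly cuts out a submanifold $Z\subset\Omega\cap\mathbb S(U)$ diffeomorphic to $X$. On $Z$, each coordinate function of $X$ equals a rational norm form divided by $x_0^2$.*

*Proof.* Introduce variables for the intermediate steps in evaluating the polynomials, using $2uv=(u+v)^2-u^2-v^2$. This replaces $X$ by a graph over $X$. So we may assume that every equation is a rational affine relation among the variables $\tau_i$ and their squares $\tau_i^2$.

For each variable $\tau$, take a plane with coordinate $t$ and two lines with coordinates $y_1,y_2$. With $\Lambda$ a large integer, take the balanced triple
$$P_1=R_1(t)+\Lambda x_0^2-y_1^2,\qquad P_2=R_2(t)+\Lambda x_0^2-y_2^2,\qquad P_3=-P_1-P_2.$$
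Also impose $t_1^2=x_0^2$. In the equations of $X$, replace $1,\tau,\tau^2$ by $x_0^2,t_1t_2,t_2^2$.

Modulo $P_1$ and $P_2$, every rational quadratic form in $t$ is a rational norm form. Thus each equation other than the $P_a=0$ can be replaced by $\mathsf q=0$ for an integer norm form $\mathsf q$. We encode it by the triple $(\mathsf q,-\mathsf q,0)$.

In the chart $x_0=1$, the equations $P_1=P_2=0$ and $t_1^2=1$ are transverse. They determine the positive numbers $t_1,y_1,y_2$ as smooth functions of $\tau=t_2$. For large $\Lambda$ this holds on a neighbourhood of $\overline X$. The remaining equations then reduce to those of $X$. ∎

## 5. Proof of Theorem A

Let $m=\lfloor p/2\rfloor\ge1$. We construct a weight with a critical point that is degenerate to order exactly $p$, and then lift a slow trajectory.

### Step 1. The weight

Apply Lemma 4.1 to the curve $\{(\tau,\tau^m,\tau^m+\tau^{m+1}):|\tau|<1\}$. Add one more plane, whose coordinate we now call $t$, and one more line. Add the norm equations
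$$|t|^2=2x_0^2,\qquad|x|^2=\Lambda'x_0^2,$$
encoded by triples as before. Here $\Lambda'$ is a large integer, and the second equation determines the new line coordinate.

These triples $P^\beta$ cleanly cut out a surface $Z\subset\Omega\cap\mathbb S(U)$. Let $x_*\in Z$ be the point with $\tau=0$ and $t=x_0(1,-1,0)$. On the unit sphere put
$$T=|t|^2,\qquad\zeta=\tfrac12\big(R_1(t)-R_2(t)\big)=\tfrac32t_3(t_1-t_2).$$
Then $(\tau,\zeta)$ are coordinates on $Z$ near $x_*$, and $T=T_*:=2/\Lambda'$ on $Z$. Since $x_0$ is constant on $Z$, there are integer norm forms $y,\tilde y$ and a number $c_0>0$ with
$$y=c_0(\tau^m+\tau^{m+1}),\qquad\tilde y=c_0\tau^m\qquad\text{on }Z.$$

Add three further triples:
$$(R_1(t)+y,\ R_2(t)-y,\ R_3(t)),\qquad(|x|^2-|t|^2,\ |t|^2-|x|^2,\ 0),\qquad(\tilde y,-\tilde y,0).$$
The enlarged family is admissible. Fix a large integer $D$ for it, as in Proposition 3.1. On $\mathbb S(U)$ define
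$$\begin{aligned}
f_0&=\sum_{\beta,a}\log(1+P_a^\beta/D),\\
f_1&=\log\big[(D+R_1+y)(D+R_2-y)(D+R_3)\big]+\kappa\log\big(D^2-(1-T)^2\big),\\
f_2&=\log(D^2-\tilde y^2).
\end{aligned}$$
The sum in $f_0$ runs over the triples defining $Z$. They are balanced, so $f_0=-\frac1{2D^2}\sum(P_a^\beta)^2+O(|P|^3)$. Thus $f_0$ and $df_0$ vanish on $Z$, and the normal Hessian of $f_0$ is negative definite.

Near $x_*$ we have $R_3=\sqrt{T^2-4\zeta^2/3}$, and the product in $f_1$ equals
$$(D+R_3)\big((D-R_3/2)^2-(\zeta+y)^2\big).$$
So $f_1$ is a function of $(T,\zeta,y)$ that is invariant under $(\zeta,y)\mapsto(-\zeta,-y)$.

Put $d_1=D+T_*$ and $d_2=D-T_*/2$. At $(T_*,0,0)$, the $T$-derivative of the first logarithm in $f_1$ is $-3T_*/(2d_1d_2)$. That of the second logarithm is positive and rational. Choose the rational number $\kappa>0$ so that they cancel. Then $(T_*,0,0)$ is a critical point of $f_1$, and
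$$f_1(T_*,\zeta,y)=\mathrm{const}+\frac{\zeta^2}{d_1d_2}-\frac{(\zeta+y)^2}{d_2^2}+O(\zeta^4+y^4).$$
Since $d_1>d_2$, this has a nondegenerate local maximum in $\zeta$ for each small $y$. The maximum value is
$$\mathrm{const}+c_1y^2+O(y^4),\qquad c_1=\frac1{d_2(d_1-d_2)}>0.\tag{5.1}$$

We will use
$$f=\varepsilon^{-1}f_0+f_1+\theta f_2,$$
where $\varepsilon>0$ is small and rational and $0\le\theta\le2c_1D^2$.

### Step 2. The order of degeneracy

Extend $\tau$ off $Z$ as the ratio $t_2/x_0$ of its own plane. Among the forms defining $Z$, divided by $x_0^2$, choose a maximal subfamily $v$ with independent differentials at $x_*$. Then $(\tau,\zeta,v)$ are local coordinates on the sphere, and $Z=\{v=0\}$. Write $\xi=(\zeta,v)$.

In these coordinates, the nonconstant Taylor coefficients of $f_0,f_1,f_2$ are rational. To see this, pass to the chart $x_0=1$, and use the plane coordinates and the squares of the line coordinates as variables. The point $x_*$ is then rational. The functions $\tau,\zeta,v$ and the arguments of the logarithms are rational functions over $\mathbb Q$.

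The functions $T-T_*,\zeta,y,\tilde y$ lie in the ideal generated by $\xi$ and $\tau^m$. So $f-f(x_*)$ lies in the square of this ideal. Give $\tau$ weight $1$ and $\xi$ weight $m$. The part of $f$ of weight $2m$ is $H(\xi,\tau^m)$ for a quadratic form $H$. For small $\varepsilon$, the form $H(\cdot,0)$ is negative definite, uniformly in $\theta$.

Hence $\partial_\xi f=0$ has a unique local solution $\xi(\tau)$, and $\xi(\tau)=O(\tau^m)$. We obtain
$$\varphi(\tau):=f(\tau,\xi(\tau))-f(x_*)=a_{2m}\tau^{2m}+a_{2m+1}\tau^{2m+1}+\cdots,\qquad a_{2m}=\frac{\det H}{\det H(\cdot,0)}.$$

The coefficients $a_i(\varepsilon,\theta)$ extend continuously to $\varepsilon=0$. Indeed, substitute $v=\varepsilon\hat v$. Both $f$ and the equations $\partial_\xi f=0$ become smooth up to $\varepsilon=0$. There the equations read
$$\partial_\zeta(f_1+\theta f_2)=0,\qquad(\partial_v^2f_0)\hat v+\partial_v(f_1+\theta f_2)=0,$$
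with all derivatives evaluated on $Z$. This system is nondegenerate in $(\zeta,\hat v)$, so the implicit function theorem applies.

By (5.1), at $\varepsilon=0$ we have $\varphi=c_1y^2-\theta\tilde y^2/D^2+O(\tau^{4m})$, with $y,\tilde y$ evaluated on $Z$. Therefore
$$a_{2m}(0,\theta)=c_0^2(c_1-\theta/D^2),\qquad a_{2m+1}(0,\theta)=2c_0^2c_1>0.$$

Fix a small rational $\varepsilon>0$.

- If $p=2m$, take $\theta=0$. Then $a_{2m}>0$.
- If $p=2m+1$, take $\theta$ to be a zero of $a_{2m}(\varepsilon,\cdot)$, which changes sign on $[0,2c_1D^2]$. Then $a_{2m+1}>0$. This $\theta$ is rational. Indeed, $f_2$ contributes a form of rank one to $H$, so $\det H$ is a nonzero affine function of $\theta$ with rational coefficients.

In both cases
$$\varphi(\tau)=a_p\tau^p+O(\tau^{p+1}),\qquad a_p>0.\tag{5.2}$$

If $\theta=0$, discard the last triple. All remaining logarithms in $f$ have positive rational coefficients. Multiplying by a large integer and applying Proposition 3.1, we get a fibre $(F,\rho)$ such that $\log w$, on the unit sphere, is a positive multiple of $f$ plus a constant. The manifold $F=G/\Gamma$ is a connected Lie group, so it is orientable.

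Fix a compact neighbourhood $\mathcal K$ of $x_*$ in $\Omega\cap\mathbb S(U)$. Fix $k\ge k_0$ as in Proposition 2.2, and take $\lambda_i=k^{-1/2}$.

### Step 3. A slow trajectory

Put $n=k\dim F+1$ and $h=k\log w|_{\mathbb S(U)}$. The weight $w^k$ is homogeneous of degree $n-1$. By (3.1), a curve $\gamma(s)=e^{-s}\omega(s)$ gives a minimal submanifold $\Sigma$ exactly when it is critical for
$$\int e^{-ns+h(\omega)}\sqrt{1+|\omega'|^2}\,ds.$$
The Euler–Lagrange equation on the sphere is
$$\nabla_s\omega'=(1+|\omega'|^2)(\nabla h+n\omega').\tag{5.3}$$

Replace $\xi$ by $\xi-\xi(\tau)$, and multiply $\varphi$ by the positive constant relating $h$ to $f$. Then
$$|\partial_\xi h|\asymp|\xi|,\qquad\partial_\tau h=\varphi'(\tau)+O(|\xi|^2).\tag{5.4}$$
The kernel of the Hessian of $h$ at $x_*$ is spanned by $e=\partial_\tau$.

Regard (5.3) as a first-order system near $(x_*,0)$. Its linearization has eigenvalues $\mu$ with $\mu^2-n\mu=h_i$, where the $h_i$ are the Hessian eigenvalues. The only eigenvalue on the imaginary axis is $0$, and it is simple. The centre manifold theorem gives a locally invariant $C^3$ curve tangent to $(e,0)$.

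Parametrize this curve by $\tau$. On it we have
$$\omega=\psi(\tau),\qquad\tau'=b(\tau),\qquad\omega'=b(\tau)\dot\psi(\tau),$$
with $b(0)=\dot b(0)=0$ and $\dot\psi(0)=e$. Then $\nabla_s\omega'=b\,\nabla_\tau(b\dot\psi)=b\cdot o(1)$ as $\tau\to0$. So (5.3) gives
$$\nabla h(\psi(\tau))=-n\,b(\tau)\,(e+o(1)).$$
The first relation in (5.4) now gives $|\xi|=O(|b|)$ on the curve. The second gives $\varphi'(\tau)=-nb(\tau)(|e|^2+o(1))$. By (5.2),
$$b(\tau)=-c_2\tau^{p-1}(1+o(1)),\qquad c_2>0.$$

A trajectory starting at small $\tau>0$ therefore exists for all later $s$. It satisfies
$$|\omega(s)-x_*|\asymp s^{-\frac1{p-2}},\qquad|\omega'(s)|\asymp s^{-\frac{p-1}{p-2}},\qquad\omega''(s)\to0.\tag{5.5}$$

### Step 4. Conclusion

A tail of this trajectory satisfies the hypotheses of Proposition 2.2. So $\Sigma$ is area-minimizing near $0$, and after a dilation it is area-minimizing in $B_1$. Its blow-ups converge, with multiplicity one, to the cone over
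$$L=\{k^{-1/2}(\rho(g_1)x_*,\dots,\rho(g_k)x_*):g_i\in F\}\cong F^k.$$

The Hausdorff distance from $L$ to the corresponding set over $\omega(s)$ is at most $|\omega(s)-x_*|$. By (2.2), it is at least a constant multiple of this. With (5.5), this proves the first estimate of Theorem A.

By the monotonicity formula, the excess of the area ratio equals
$$\int_{\Sigma\cap B_r}\frac{|x^\perp|^2}{|x|^{n+2}}\,d\mathcal H^n\asymp\int_{|\log r|}^\infty|\omega'|^2\,ds\asymp|\log r|^{-\frac p{p-2}}.$$
This proves the second estimate. ∎

## 6. Proof of Theorem B

We first show that weighted minimal submanifolds concentrate on a nondegenerate maximum set of the weight. The linearized problem has resonances. We avoid them by a spectral gap argument of the kind used by Malchiodi and Montenegro [MM] and by Mahmoudi, Mazzeo and Pacard [MMP].

**Proposition 6.1.** *Let $Z$ be a closed submanifold, of dimension $m\ge1$ and positive codimension, in a Riemannian manifold. Let $\Phi$ be smooth, with $\Phi=0$ and $d\Phi=0$ on $Z$, and with negative definite normal Hessian $-P$. Then there are $K_i\to\infty$ and smooth normal graphs over $Z$, converging to $Z$, that are nondegenerate critical points of $\int e^{K_i\Phi}d\mathrm{vol}$.*

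*Proof.* Write $\varepsilon=1/K$. The weighted area of the graph of a small normal section $u$ is
$$\mathcal E_\varepsilon(u)=\int_Ze^{\Phi(u)/\varepsilon}J(u,\nabla u),$$
where $J$ is the area integrand. Its $L^2$ gradient is
$$\mathcal G_\varepsilon(u)=\varepsilon^{-1}e^{\Phi(u)/\varepsilon}\big(\varepsilon\mathcal M(u)+\mathcal B(u)\big).$$
Here $\mathcal M$ is the Euler–Lagrange operator of area, and $\mathcal B(u)=J\Phi_u-J_{\nabla u}\cdot\nabla[\Phi(u)]$. In particular, $\mathcal B(0)=0$ and $D\mathcal B(0)=-P$.

Fix an integer $l>m/2$. Put $\kappa=m+l+1$ and $d=2\kappa+5$.

**Approximate solution.** Since $P$ is invertible, we can solve $\varepsilon\mathcal M+\mathcal B=0$ order by order in $\varepsilon$. This gives smooth sections $u_1,\dots,u_d$ such that $u_\varepsilon=\sum_{j=1}^d\varepsilon^ju_j$ satisfies
$$\|\mathcal G_\varepsilon(u_\varepsilon)\|_{H^l}\le CK^{-d}.$$

**Spectral gap.** The functions $\Phi(u_\varepsilon)/\varepsilon$ and $\Phi_u(u_\varepsilon)/\varepsilon$ are smooth up to $\varepsilon=0$, and the first vanishes there. Therefore
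$$D^2\mathcal E_\varepsilon(u_\varepsilon)[v,v]=\mathcal A_\varepsilon(v,v)-K\int_Z\langle Pv,v\rangle.$$
Here $\mathcal A_\varepsilon$ is the integral of a quadratic form in $(v,\nabla v)$ whose coefficients are smooth up to $\varepsilon=0$. At $\varepsilon=0$ its principal part is $|\nabla v|^2$.

Let $\lambda_j(\varepsilon)$ be the eigenvalues of $\mathcal A_\varepsilon$ relative to $\int\langle Pv,v\rangle$. For a large constant $C_0$, the form $\mathcal A_\varepsilon+C_0\int\langle P\cdot,\cdot\rangle$ is uniformly equivalent to the squared $H^1$ norm. The min-max principle and Weyl's law give
$$\lambda_j(\varepsilon)+C_0\asymp j^{2/m},\qquad|\lambda_j(\varepsilon)-\lambda_j(\varepsilon')|\le Cj^{2/m}|\varepsilon-\varepsilon'|.$$

Let $K$ range over $[K_0,K_0+1]$ with $K_0$ large. Only indices $j\le CK_0^{m/2}$ can satisfy $|\lambda_j(1/K)-K|\le1$. For these indices, $K\mapsto\lambda_j(1/K)$ has Lipschitz constant $O(1/K_0)$. So $K-\lambda_j(1/K)$ increases with slope at least $\frac12$.

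It follows that the set of $K$ with $|\lambda_j(1/K)-K|<K^{-m}$ for some $j$ has measure $O(K_0^{-m/2})$. Choose $K$ outside this set. The self-adjoint operator $\mathcal L=D\mathcal G_\varepsilon(u_\varepsilon)$ then satisfies $\|\mathcal L^{-1}\|_{L^2\to L^2}\le CK^m$. Iterating the elliptic estimate
$$\|v\|_{H^{i+2}}\le C\big(\|\mathcal Lv\|_{H^i}+K\|v\|_{H^i}\big)$$
gives $\|\mathcal L^{-1}\|_{H^l\to H^{l+2}}\le CK^\kappa$.

**Exact solution.** The space $H^l$ is an algebra. On the ball $\|u-u_\varepsilon\|_{H^{l+2}}\le\varepsilon$, the function $\Phi(u)/\varepsilon$ is bounded in $H^l$. Hence $\|D^2\mathcal G_\varepsilon\|\le CK^3$ there, as a map from $H^{l+2}$ to $H^l$.

Consider the map
$$v\mapsto v-\mathcal L^{-1}\mathcal G_\varepsilon(u_\varepsilon+v)$$
on the ball of radius $K^{-\kappa-4}$ in $H^{l+2}$. Its derivative has norm $O(1/K)$, and its value at $0$ has norm $O(K^{-\kappa-5})$. So it has a fixed point $v$, and $D\mathcal G_\varepsilon(u_\varepsilon+v)$ is invertible. The solution is smooth by elliptic regularity. ∎

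### Step 1. Rational equations for $M$

We use a variant of Nash's argument [N]. Embed $M$ in a Euclidean space, with nearest point projection $\pi$. Near $M$, let $A_0(x)$ be $+1$ on the normal space and $-1$ on the tangent space at $\pi(x)$. Let $v_0(x)=x-\pi(x)$.

On a compact neighbourhood of $M$, approximate $A_0$ and $v_0$ in $C^1$ by rational polynomial maps $A$ and $v$, with $A$ symmetric. For a symmetric matrix $W$, consider the equations
$$W^2=A(x)^2,\qquad(W+A(x))\,v(x)=0.$$
Near $M\times\{I\}$ the first equation is transverse and gives $W=|A(x)|$. Then $(|A|+A)v$ is a section of the positive eigenbundle of $A$, and it is $C^1$-close to $2v_0$. So it vanishes transversally along a submanifold diffeomorphic to $M$. Thus these rational equations cleanly cut out a copy of $M$.

Lemma 4.1 now gives balanced integer triples $P^1,\dots,P^B$ that cleanly cut out a copy of $M$. Adding the zero triple if necessary, we may assume that $B$ is even.

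### Step 2. Making $\Gamma$ trivial

Add lines with coordinates $z_1,\dots,z_B$, and define
$$\hat P_a^\beta=P_a^\beta+\tfrac18(z_\beta^2-x_0^2)\quad(1\le\beta\le B),\qquad\hat P_a^0=-\tfrac18\sum_{\beta=1}^B(z_\beta^2-x_0^2).$$
This is an admissible family, and $\sum_{\beta,a}\hat P_a^\beta=0$. Its forms have the same linear span as the $P_a^\beta$ together with the $z_\beta^2-x_0^2$. So it cleanly cuts out a submanifold $Z\cong M$ of $\Omega\cap\mathbb S(U)$.

Take $D$ with $8D$ odd. Condition (3.2) for any plane gives $\sum_{\beta=0}^B\epsilon_\beta\equiv0$. For the line $z_\beta$ it then gives $\epsilon_\beta\equiv\epsilon_0$. Since $B+1$ is odd, all $\epsilon_\beta$ are even. Hence $\Gamma$ is trivial.

### Step 3. The minimal embedding

Apply Proposition 6.1 to $Z\subset\mathbb S(U)$ and $\Phi=-\sum(\hat P_a^\beta)^2$. Fix one value $K$ and a nondegenerate critical graph contained in $\Omega$.

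Let $D\to\infty$ with $8D$ odd, and take every $n_\beta$ equal to $\lceil4KD^2\rceil$. The forms $\hat P_a^\beta$ sum to zero. So, on the sphere and up to an additive constant,
$$\log w=\frac{\lceil4KD^2\rceil}2\sum_{\beta,a}\log\big(1+\hat P_a^\beta/D\big)\longrightarrow K\Phi\quad\text{in }C^\infty.$$

By nondegeneracy and the implicit function theorem, for large $D$ there is a submanifold $X\cong M$ of $\Omega\cap\mathbb S(U)$ that is critical for $\int w\,d\mathrm{vol}$ within the sphere. This means that $H_X-(\nabla\log w)^\perp$ is radial.

By Proposition 3.1, the set $L=\{\rho(g)x:x\in X,\ g\in G\}$ is an embedded minimal submanifold of a unit sphere. It is diffeomorphic to $M\times(\mathbb S^3)^{k_1}$, where $k_1=\sum n_\beta$.

### Step 4. The minimizing cone

Form the minimal product of $L$ with $j$ copies of $\mathbb S^3$. That is, scale each factor by the square root of its dimension divided by the total dimension. The result is a minimal embedding of $M\times(\mathbb S^3)^{k_1+j}$ in a unit sphere [TZ, Z1].

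A closed submanifold of a unit sphere is a fibre over $(0,\infty)\subset\mathbb R$. If $M$ is orientable, Proposition 2.2 therefore applies for all large $j$, with $\gamma$ a ray. This case of the proposition is Zhang's theorem [Z1]. The cone is area-minimizing near its vertex, and hence everywhere by scaling. ∎
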